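# Exact fluctuation constants for IDLA with sources in a hyperplane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider internal diffusion limited aggregation in $\mathbb Z^d$ with $n$ particles sent from each site of a hyperplane. Inside a strip of polynomial size, the aggregate is known to differ from a slab by $O(\sqrt{\log n})$ when $d\ge3$ and by $O(\log n)$ when $d=2$. We prove that these orders are attained, and we identify the leading constants of the inner and outer errors in every dimension. For $d\ge 3$ the two constants differ. They come from large deviation estimates at a single site which are uniform in $n$.

## 1. Introduction

Internal Diffusion Limited Aggregation (IDLA) builds a random subset of $\mathbb Z^d$ from simple random walks, called *particles*, which are released one after another and stop at the first unoccupied site they visit. When all particles start from the origin, the limit shape is a Euclidean ball, by a theorem of Lawler, Bramson and Griffeath [15]. For an aggregate of radius $r$, Asselah and Gaudillière [1, 2] and Jerison, Levine and Sheffield [11, 12] bounded the deviations from this ball by $C\log r$ when $d=2$ and by $C\sqrt{\log r}$ when $d\ge3$. Averaged fluctuations are Gaussian, both on $\mathbb Z^d$ [13] and on cylinders [6].

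Less is known about the true size of the deviations. For $d\geq 3$, it is shown in [3] that the inner error exceeds $c\sqrt{\log r}$ infinitely often, and that a given site at depth $h$ is vacant with probability at most $e^{-ch^2}$. Jerison, Levine and Sheffield [11, 12] predicted that the error in a fixed direction is of order one when $d\ge3$, and that $\log r$ is the correct order of the maximal error in the plane. The second question is still listed as open in [6].

We study the model with infinitely many sources of Chenavier, Coupier and Rousselle [9] ($d=2$) and of Chenavier, Coupier, Penner and Rousselle [7] ($d\ge3$); see also [8]. Write $x=(x_1,\bar x)\in\mathbb Z\times\mathbb Z^{d-1}$, let $\|\cdot\|$ be the supremum norm, and set
$$\mathcal H=\{x_1=0\},\qquad \mathbb Z_L=\{\|\bar x\|\le L\},\qquad \mathcal R=\{|x_1|\le n/2\}.$$
Let $A_n[M]$ be the aggregate produced by $n$ particles from each site of $\mathcal H\cap\mathbb Z_M$, and let $A=A_n[\infty]$ be the increasing union of these sets. The inner and outer errors of $A$ in the strip $\mathbb Z_L$ are
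$$\delta_I(n,L)=\max_{x\in\mathbb Z_L\setminus A}\big(\tfrac n2-|x_1|\big)_+,\qquad \delta_O(n,L)=\max_{x\in\mathbb Z_L\cap A}\big(|x_1|-\tfrac n2\big)_+ .$$
The shape theorem of [7] states that for $d\ge3$ and $L=n^\alpha$, almost surely, both errors are eventually at most $C\sqrt{\log n}$, for some constant $C=C(d,\alpha)$. The corresponding bound in [9] is $C\log n$.

Our results involve two constants, defined for $d\ge3$. Let $G$ be the Green function of the simple random walk. For a finite set $B$, let $q_B(x,y)$ be the probability that a walk started at $x$ visits $y$ before leaving $B$. For $\theta>0$ put
$$\Phi(\theta)=\sup\left\{\frac{(\|x\|-\theta|B|)_+}{\log(1/q_B(0,x))}:\ B\text{ finite and connected},\ 0,x\in B,\ x\ne0\right\},$$
and define
$$\kappa_I=\frac d{G(0)},\qquad \kappa_O=\Big(4\int_0^1\Phi(\theta)\,d\theta\Big)^{-1}.$$
We show in Section 3 that $0<\kappa_O\le\frac12\operatorname{arcosh}d<\kappa_I$. For $d=3$, this gives $\kappa_O<0.89$, while $\kappa_I\approx1.98$.

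**Theorem 1.1 (Sharp shape theorem).** *Let $\alpha\ge1$. The following limits hold in probability as $n\to\infty$. If $d\ge3$, then*
$$\frac{\delta_I(n,n^\alpha)}{\sqrt{\log n}}\to\sqrt{\frac{\alpha(d-1)}{\kappa_I}},\qquad \frac{\delta_O(n,n^\alpha)}{\sqrt{\log n}}\to\sqrt{\frac{\alpha(d-1)}{\kappa_O}} .$$
*If $d=2$, then*
$$\frac{\delta_I(n,n^\alpha)}{\log n}\to\sqrt{\frac\alpha\pi},\qquad \frac{\delta_O(n,n^\alpha)}{\log n}\to\sqrt{\frac\alpha\pi}.$$

Thus the orders found in [7, 9] cannot be improved. For $d\ge3$ the aggregate sticks out of the slab strictly further than it falls short of it. In these dimensions, Theorem 1.1 rests on the following estimate.

**Theorem 1.2 (Deviations at one site).** *Let $d\ge3$. As $h\to\infty$, uniformly in $n\ge2$ and in $z$,*
$$\mathbb P(z\notin A)=e^{-(\kappa_I+o(1))h^2}\quad\text{if }|z_1|=\tfrac n2-h\ge1,$$
$$\mathbb P(z\in A)=e^{-(\kappa_O+o(1))h^2}\quad\text{if }|z_1|=\tfrac n2+h .$$

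In particular, the errors $\delta_I(n,0)$ and $\delta_O(n,0)$ on a fixed line have Gaussian tails, uniformly in $n$. This uniformity also lets us treat strips of arbitrary size.

**Theorem 1.3 (Arbitrary strips).** *Let $d\ge3$.*

1. *As $L\to\infty$, uniformly in $n\ge2$, the ratio of $\delta_O(n,L)$ to $\sqrt{(d-1)\log L/\kappa_O}$ tends to $1$ in probability.*
2. *As $n,L\to\infty$, the ratio of $\delta_I(n,L)$ to $\min\big(n/2,\sqrt{(d-1)\log L/\kappa_I}\big)$ tends to $1$ in probability.*
3. *Let $\alpha,b>0$ and $\bullet\in\{I,O\}$. The series $\sum_n\mathbb P\big(\delta_\bullet(n,n^\alpha)>b\sqrt{\log n}\big)$ converges if $\kappa_\bullet b^2>\alpha(d-1)+1$, and diverges if $\kappa_\bullet b^2<\alpha(d-1)+1$.*

By item 3, the almost sure statement of [7] holds for every $C>\sqrt{(\alpha(d-1)+1)/\kappa_O}$, however the aggregates for different $n$ are coupled. It fails for every smaller $C$ when they are independent.

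Theorems 1.1 and 1.2 confirm, for hyperplane sources, the two predictions of [11, 12] recalled above. Our proofs use translation invariance, and we do not settle the single-source versions. Nor do we know a closed form for $\kappa_O$.

Each constant has its own origin. For $d\ge3$, a site at depth $h$ should be visited about $dh^2$ times, by particles that make $G(0)$ visits each. It stays vacant if none of them comes, and this gives $\kappa_I$. A site at height $h$ is reached through a thin tentacle. Widening the tentacle costs additional particles but helps all later ones to pass, and $\Phi$ describes this trade-off. For $d=2$, holes and tentacles are of lower order. The boundary follows a logarithmically correlated field, in agreement with [13], and we compute the maximum of that field.

Several tools come from earlier work. Lemma 2.1 is a multiplicative form of the Green function comparison of [15], of the exponential estimates of [2], and of the harmonic martingales of [11]. Lemma 3.1 is due to Asselah and Gaudillière [2, 4]. Tentacles were bounded from above in [11, 4] and constructed in [3], with unspecified constants. Mass transport was used for this model in [7, 9]. The second moment argument of Section 6.2 follows a standard scheme for logarithmically correlated fields [5, 14].

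Section 2 collects estimates valid in all dimensions. Section 3 determines the cost of a tentacle. Section 4 proves the upper bounds for $d\ge3$, and Section 5 proves the matching lower bounds. Section 6 treats the planar case.

## 2. First properties

Throughout, $n\ge2$ and $r_0=\lceil n/2\rceil$. The *depth* of a site is $t(x)=n/2-|x_1|$. A *layer* is a set $\{x_1=j\}$, and a *line* is a set $\mathbb Z\times\{\bar x\}$. A *weight* is a nonnegative function whose sum over each layer is at most $1$. We write $\sum_Bf=\sum_{x\in B}f(x)$ and $\Delta f(x)=\frac1{2d}\sum_{y\sim x}f(y)-f(x)$. The constants $c,C>0$ depend only on $d$ and on parameters that have been fixed. We set $\nu=1$ if $d\ge3$ and $\nu=\log n$ if $d=2$.

### 2.1 Abelian property and frozen aggregates

We use the stack representation of Diaconis and Fulton [10]. Each site carries a stack of independent, uniformly chosen neighbours. *Toppling* a site that holds at least two particles sends one of them to the next neighbour in the stack. For a finite initial configuration, the final configuration and the number of topplings at each site do not depend on the order of the topplings. We may therefore run the particles one at a time, or in stages.

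For an integer $N\ge0$, let $D_N=\{|x_1|<N\}$ and $\partial D_N=\{|x_1|=N\}$. In the process *frozen at level $N$*, only sites of $D_N$ may topple. Start it from $n$ particles on each site of $\mathcal H\cap\mathbb Z_M$. The final configuration and the numbers of topplings increase with $M$, and we denote their limits by $\sigma=\sigma^N$ and $u=u^N$. Set
$$A^N=\{x\in D_N:\sigma(x)=1\}\subset A .$$
Any two increasing sequences of finite sets exhausting $\mathcal H$ are interlaced. Hence the laws of $A$ and $(\sigma,u)$ are invariant under the translations of $\mathcal H$. They are also invariant under $x_1\mapsto-x_1$. In particular
$$\omega_N=\mathbb E\,\sigma^N(y),\qquad y\in\partial D_N,$$
does not depend on $y$. Comparison with walks that never settle gives $\omega_N\le n/2$ for $N\ge1$.

### 2.2 Random walk estimates

Let $G_r$ be the Green function of the walk killed on leaving $D_r$, extended by zero. Let $0\le z_1<r$ and $k=r-z_1$. The function $G_r(\cdot,z)$ is subharmonic away from $z$. Projecting on the first coordinate gives
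$$\sum_{x_1=j}G_r(x,z)=\frac{dk(r+j)}r-2d(j-z_1)_+\ \le\ 2dk\qquad(|j|\le r),\tag{2.1}$$
and therefore
$$\sum_{\mathcal H}G_r(\cdot,z)=dk,\qquad\sum_{\mathbb Z^d}G_r(\cdot,z)=d(r^2-z_1^2).\tag{2.2}$$

For $y_1=r$, let $P_r^y(x)$ be the probability that a walk from $x$ leaves $D_r$ at $y$. On $D_r$ it equals $G_r(x,y-e_1)/2d$. It is a weight, with sum $(r+j)/2r$ on layer $j$. Thus $\sum_{\mathcal H}P_r^y=1/2$, and $\sum_{\mathcal R}P_r^y\in[\frac n2,\frac{n+1}2]$ when $r>n/2$.

We use the following standard bounds (see [16, Chapters 4, 6 and 8]). For $x\in D_r$,
$$P_r^y(x)\le \frac{C(r-x_1)}{\|x-y\|^d},\tag{2.3}$$
$$P_r^y(x)\ge cH^{1-d}\quad\text{if }x_1\ge0,\ \ H\le r-x_1\le3H,\ \ \|\bar x-\bar y\|\le H.\tag{2.4}$$
The first is the bound for a half-space. The second follows from the exit distribution of a cube and the Harnack inequality. By (2.3), the sum of $(P_r^y)^2$ over layer $j<r$ is at most $C(r-j)^{1-d}$. Hence $\sum(P_r^y)^2\le C\nu$, provided that $r\le n$ when $d=2$.

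For $d\ge3$ we have $G(x)\le C(1+\|x\|)^{2-d}$ and $G(0)<2$. In particular, a walk visits a given site other than its starting point with probability at most $1-1/G(0)<1/2$. Reflection in the layer $r$ gives $G_r(x,z)\le Ck\|x-z\|^{1-d}$. Using the bound on $G$ for $\|x-z\|\le k$ and this one elsewhere, we get
$$\sum_xG_r(x,z)^2\le Ck\qquad(d\ge3).\tag{2.5}$$

### 2.3 A product inequality

**Lemma 2.1.** *Let $N\ge1$ and let $B\subset D_N$ be finite. Let $g\ge-1$ be a summable function on $D_N\cup\partial D_N$ such that $g>-1$ outside $B$ and $\Delta g\le0$ on $D_N\setminus B$. Then*
$$\mathbb E\Big[\mathbf 1_{B\cap A^N=\emptyset}\exp\Big(\sum_{B^c}\sigma\log(1+g)+\sum_{D_N\setminus B}\frac{u\,|\Delta g|}{1+g}\Big)\Big]\le\prod_{s\in\mathcal H}(1+g(s))^n\le \exp\Big(n\sum_{\mathcal H}g\Big).$$
*The first inequality is an equality if $B=\emptyset$ and $g$ is the difference of two nonnegative summable functions that are harmonic on $D_N$.*

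*Proof.* Fix $M$, and consider the product of $1+g$ over the positions of all particles. A toppling at $x\notin B$ multiplies it by a factor with conditional mean
$$1-\frac{|\Delta g(x)|}{1+g(x)}\le\exp\Big(-\frac{|\Delta g(x)|}{1+g(x)}\Big).$$
Compensating by these exponentials gives a nonnegative supermartingale. We stop it if a particle is in $B$, in which case $B$ meets $A^N$. This proves the inequality for finite $M$. Since $\mathbb E\sigma$ is bounded, $\sum_{B^c}\sigma|\log(1+g)|$ is almost surely finite, and Fatou's lemma allows us to let $M\to\infty$.

If $g=g_1-g_2$ as in the last statement, the product is a bounded martingale for each $M$. Its final value is dominated by $\prod(1+g_1)^\sigma$, which is integrable by the first part. ∎

We use the lemma mostly through the inequality $\log(1+g)\ge g-g^2$, valid for $g\ge-1/2$. If $g\le0$ vanishes outside $D_N$ and $g\ge-1/2$ outside $B$, then the lemma yields
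$$\mathbb P(B\cap A^N=\emptyset)\le\exp\Big(n\sum_{\mathcal H}g-\sum g+\sum g^2\Big).\tag{2.6}$$
For $N>n/2$ and $g\ge0$, set $\operatorname{Hol}(g)=\sum_{\mathcal R\setminus A^N}g$. Then
$$\sum_{\mathcal R}\sigma\log(1+g)\ge\sum_{\mathcal R}g-\sum_{\mathcal R}g^2-\operatorname{Hol}(g).\tag{2.7}$$

**Lemma 2.2.** *Let $N>n/2$, with $N\le n$ if $d=2$. For any $z\in\mathcal R$, any weight $\phi$ and any $y\in\partial D_N$,*
$$\mathbb P(z\notin A^N)\le e^{C\nu-t(z)/2},\qquad\mathbb E\,e^{c\operatorname{Hol}(\phi)}\le e^{C\nu},\qquad\mathbb E\,e^{c\sigma(y)}\le e^{C\nu}.$$
*Consequently, for every $\varepsilon\in(0,1)$,*
$$\omega_N\le C_\varepsilon\,\nu\,\mathbb P(\sigma(y)\ge1)^{1-\varepsilon}.\tag{2.8}$$

*Proof.* Assume $z_1\ge0$. The first bound is (2.6) with $B=\{z\}$ and $g=-G_{z_1+1}(\cdot,z)/4d$, together with (2.1) and (2.2).

The sites of depth less than $s$ contribute at most $2s+2$ to $\operatorname{Hol}(\phi)$, and the others contribute at most $Ce^{C\nu-s/2}$ in mean. Hence $\mathbb P(\operatorname{Hol}(\phi)\ge2s+3)\le Ce^{C\nu-s/2}$, which gives the second bound.

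Assume $y_1=N$. Lemma 2.1 and (2.7) with $g=P_N^y$ give
$$\mathbb E\exp\big(\sigma(y)\log2-\operatorname{Hol}(g)\big)\le e^{C\nu}.$$
The third bound follows from the second and the Cauchy–Schwarz inequality. It implies that the $L^p$ norm of $\sigma(y)$ is at most $C_p\nu$ for every $p$, and Hölder's inequality gives (2.8). ∎

### 2.4 Mass transport

**Lemma 2.3.** *For $N\ge1$, the mean number of sites of $A\setminus A^N$ on a given line is at most $2\omega_N$.*

*Proof.* Fix $M_0$. By monotonicity, each line of $\mathbb Z_{M-M_0}$ contains on average at least as many sites of $A_n[M]$ as the line $\mathbb Z\times\{0\}$ contains sites of $A_n[M_0]$. Since $|A_n[M]|=n(2M+1)^{d-1}$, letting $M\to\infty$ and then $M_0\to\infty$ shows that a line contains on average at most $n$ sites of $A$.

In the frozen process, a particle stops at the latest when its walk leaves $D_N$. So, as $M\to\infty$, an expected proportion $1-o(1)$ of the particles from $\mathcal H\cap\mathbb Z_M$ stop in $\mathbb Z_M$. By monotonicity and translation invariance, the sum of $\mathbb E\sigma$ over a line is at least $n$. A line therefore contains on average at least $n-2\omega_N$ sites of $A^N$. ∎

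## 3. The cost of a tentacle

In Sections 3 to 5, the terms $o(1)$ refer to $h\to\infty$ or $H\to\infty$, and are uniform in $n$. We begin with the crossing estimate of [2, 4], for which we give a short proof.

**Lemma 3.1.** *For $d\ge2$ and any finite set $B$ containing $x$ and $y$,*
$$q_B(x,y)\le2\exp\Big(-c\big(\|x-y\|^d/|B|\big)^{1/(d-1)}\Big).$$

*Proof.* We may assume that $B$ is connected and that $y_1-x_1=w:=\|x-y\|\ge1$, so that $|B|\ge w$. Let $\rho=\lceil K(|B|/w)^{1/(d-1)}\rceil$, where $K$ is a large constant. Between $x$ and $y$ there are $m=\lfloor w/2\rho\rfloor$ disjoint open slabs of width $2\rho$. If $m\ge1$, at least half of them contain at most $2|B|/m\le8K^{1-d}\rho^d$ sites of $B$.

Start a walk on the middle layer of such a slab, and run it for $\lfloor\rho^2/4\rfloor$ steps. It leaves the slab with probability at most $1/4$, by Doob's inequality. It ends at a site of $B$ in the slab with probability at most $CK^{1-d}\le1/4$, by the heat kernel bound. Thus it leaves $B$ before leaving the slab with probability at least $1/2$. The strong Markov property gives $q_B(x,y)\le2^{-m/2}$. ∎

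Let $d\ge3$. Since $q_B(x,y)\le1/2$ for $x\ne y$, the lemma gives
$$\|x-y\|\le C|B|^{1/d}\big(\log(1/q_B(x,y))\big)^{(d-1)/d}.\tag{3.1}$$
By Young's inequality, $\Phi(\theta)\le C\theta^{-1/(d-1)}$. This is integrable at $0$, so $\kappa_O>0$. The function $\Phi$ is nonincreasing and vanishes on $[1,\infty)$. By its definition, whenever $q_B(x,y)>0$,
$$\|x-y\|\le\theta|B|+\Phi(\theta)\log(1/q_B(x,y)).\tag{3.2}$$

For the segment $B=\{0,e_1,\dots,we_1\}$, we have $q_B(0,we_1)=\sinh\gamma/\sinh((w+1)\gamma)$ with $\cosh\gamma=d$. Letting $w\to\infty$ gives $\Phi(\theta)\ge(1-\theta)/\gamma$. Hence $\kappa_O\le\gamma/2<d/2<\kappa_I$, as announced.

### 3.1 Thin tentacles are expensive

**Proposition 3.2.** *Let $h$ be a large integer, let $z\in D_N$ with $z_1>h$, and let $U=\{x\in D_N:\|x-z\|\le h\}$.*

1. *If $d\ge3$ and $\beta>0$ is fixed, then $\mathbb P\big(z\in A^N,\ |A^N\cap U|\le h^{d-\beta}\big)\le e^{-(\kappa_O-o(1))h^2}$.*
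2. *If $d=2$ and $v\geq1$, then $\mathbb P\big(z\in A^N,\ |A^N\cap U|\le v\big)\le\exp(-ch^3/v+Ch\log h)$.*

*Proof.* It suffices to prove these bounds for finite $M$. We run the particles one at a time. There is no source in $U$, and particles can enter $U$ only at a site of $Y=\{y\in U:\|y-z\|=h\}$.

For $x\in T\subset U$, let $f_T(x)$ be the probability that a walk from $x$ visits $Y\cap T$ before leaving $T$. With $K=6d+4$, define
$$\chi_T(x)=\big(\log(1/f_T(x))-K\log h\big)_+,\qquad\operatorname{Cost}(T)=\sum_{x\in T}\chi_T(x).$$

*Step 1: the cost has an exponential tail.* Suppose that a particle enters $U$ at $y$, at a time when the occupied part of $U$ is a set $T$ not containing $z$. Let $p(x)$ be the probability that it settles at $x\in U\setminus T$ before leaving $U$. The Green function of $T\cup\{x\}$ is symmetric, and it is bounded by the mean exit time of $U$, which is at most $h^3$. Hence
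$$p(x)\le h^3f_{T\cup\{x\}}(x).$$

On the other hand, $\sum_xp(x)\ge q_U(y,z)\ge h^{-4d}$. Indeed, $U$ is a box whose sides have length between $h$ and $2h+1$. In continuous time the coordinates of the walk are independent. Each of them stays in its interval up to time $Ch^2$, and is then at a prescribed point, with probability at least $ch^{-3}$.

Since $|U|\le h^{d+1}$, we obtain
$$\sum_xp(x)e^{\chi_{T\cup\{x\}}(x)}\le\sum_xp(x)+|U|h^{3-K}\le(1+h^{-d})\sum_xp(x).$$
So the product of the factors $e^{\chi_{T\cup\{x\}}(x)}/(1+h^{-d})$, taken over the successive settlements in $U$, is a supermartingale until $z$ is occupied.

From now on, let $T$ be the occupied part of $U$ just after $z$ is added. Each site of $T$ is joined to $Y$ inside $T$. Since $\chi$ decreases when the set grows, and $(1+h^{-d})^{|U|}\le C$, we get
$$\mathbb P\big(z\text{ gets occupied and }\operatorname{Cost}(T)\ge s\big)\le Ce^{-s}.$$
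It remains to bound $\operatorname{Cost}(T)$ from below, which is a deterministic problem.

*Step 2: the case $d=2$.* At least $h/2$ sites of $T$ lie within distance $h/2$ of $z$. If $|T|\le v$, each of them satisfies $f_T(x)\le2|U|e^{-ch^2/v}$, by Lemma 3.1. This proves item 2.

*Step 3: slicing.* Let $d\ge3$ and $|T|\le h^{d-\beta}$. Write $f=f_T$, extended by zero, and $a=\log(2d)$. Define the *level* of $x\in T$ as $\lfloor a^{-1}\log(1/f(x))\rfloor$. The function $f$ is harmonic on $T\setminus Y$ and equals $1$ on $T\cap Y$. Hence the levels of two neighbouring sites of $T$ differ by at most $1$.

Let $m=\lceil\log^2h\rceil$ and $k_i=k_0+im$, where $0\le k_0<m$. For $i\ge2$, let $B_i$ be the set of sites of $T$ whose level lies in $[k_i,k_{i+1}+1]$. A site belongs to at most two of these sets, and to two of them only if its level is congruent to $k_0$ or $k_0+1$ modulo $m$. So we can choose $k_0$ such that
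$$\sum_{i\ge2}\sum_{B_i}\chi_T\le(1+2/m)\operatorname{Cost}(T).$$
Moreover, $\chi_T\ge ak_i-K\log h\ge a(i-1)m$ on $B_i$.

Let $x$ have its level in $(k_i,k_{i+1}]$. Run a walk from $x$ until it reaches level $k_i$ or leaves $B_i$. Up to that time, $f$ is a martingale along the walk. The final value of $f$ is at most $e^{-ak_i}$ in the first case, and at most $e^{-a}f(x)$ in the second. Since $f(x)>e^{-a(k_{i+1}+1)}$, the first case has probability at least $\frac12e^{-a(m+1)}$. As there are at most $|U|$ possible end points, some site $x'$ of level $k_i$ satisfies
$$\log(1/q_{B_i}(x,x'))\le(1+o(1))am .$$
For $\mu>0$, we apply (3.2) with $\theta=a(i-1)m/\mu$ and get
$$\|x-x'\|\le\frac1\mu\sum_{B_i}\chi_T+(1+o(1))\,am\,\Phi\Big(\frac{a(i-1)m}\mu\Big).\tag{3.3}$$

*Step 4: summing over the slices.* Starting from $z$, repeat this construction until a site $x^*$ of level at most $k_2$ is reached. Then $f(x^*)\ge e^{-C\log^2h}$, so $\log(1/q_T(x^*,y))\le C\log^2h$ for some $y\in Y$. By (3.1),
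$$\|x^*-y\|\le Ch^{1-\beta/d}\log^2h=o(h).$$
We sum (3.3) over the slices and use that $\Phi$ is nonincreasing, with integral $1/(4\kappa_O)$. This gives
$$(1-o(1))h\le\|z-x^*\|\le(1+o(1))\Big(\frac{\operatorname{Cost}(T)}\mu+\frac\mu{4\kappa_O}\Big).$$
The choice $\mu=2\kappa_Oh$ yields $\operatorname{Cost}(T)\ge(\kappa_O-o(1))h^2$. ∎

### 3.2 An optimal tentacle

**Proposition 3.3.** *Let $d\ge3$ and $\varepsilon>0$. There is $K$ such that, for every large integer $h$, one can find distinct sites $0=v_0,v_1,\dots,v_p$ with $p\le Kh$, one of which has first coordinate $h$, such that*
$$\prod_{j=1}^pq_{\{v_0,\dots,v_j\}}(0,v_j)\ge e^{-(\kappa_O+\varepsilon)h^2}.$$

*Proof.* Let $\kappa=\kappa_O+\varepsilon/2$, let $m$ be a large integer, and let $\theta_i=i/m$. For $1\le i<m$, choose a pair $(B_i,x^i)$ that nearly achieves $\Phi(\theta_i)$. By symmetry we may assume that the first coordinate of $x^i$ is $w_i=\|x^i\|$. Put $s_i=\log(1/q_{B_i}(0,x^i))$ and
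$$a=\frac1m\sum_i\frac{w_i}{s_i},\qquad b=\frac1m\sum_i\frac{\theta_i|B_i|}{s_i}.$$
Since $a-b$ approximates a Riemann sum of $\Phi$, we can ensure that $a-b\ge1/(4\kappa)$. Then
$$\frac b{a^2}\le\frac{a-1/(4\kappa)}{a^2}\le\kappa .$$

Let $\mu=h/a$. For $i=1,\dots,m-1$ in turn, take $\lceil\mu/(ms_i)\rceil$ translates of $B_i$, which we call *blocks*. Each block has an entrance and an exit, the images of $0$ and $x^i$. Place the entrance of the first block at the origin, and the entrance of every other block at the exit of the previous one. The union is connected and has $O(h)$ sites. The last exit has first coordinate at least $a\mu=h$.

List the sites block after block, skipping repetitions, and within each block by increasing graph distance from its entrance. To reach a new site in a copy of $B_i$ through sites already listed, a walk may first cross all previous blocks from entrance to exit. This has probability at least $e^{-\theta_i\mu-O(1)}$. It may then follow a fixed path of length at most $|B_i|$. Hence minus the logarithm of the product is at most
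$$\sum_i\Big(\frac\mu{ms_i}+1\Big)|B_i|\,(\theta_i\mu+O(1))=b\mu^2+O(\mu)\le\kappa h^2+O(h).\qquad∎$$

## 4. A sharp global upper bound

In this section $d\ge3$. To apply Proposition 3.2, we must show that few sites are occupied above $\mathcal R$, except on an event much less likely than $e^{-Ch^2}$. Such an excess has to be compensated by holes, so we begin with them. For $t(z)\ge1$, formula (2.2) gives
$$n\sum_{\mathcal H}G_{r_0}(\cdot,z)-\sum G_{r_0}(\cdot,z)=d(r_0-|z_1|)(n-r_0-|z_1|)\ge d\big(t(z)^2-\tfrac14\big).\tag{4.1}$$

**Proposition 4.1.** *If $t(z)=h\ge1$, then $\mathbb P(z\notin A)\le\exp(-\kappa_Ih^2+Ch)$.*

*Proof.* Apply (2.6) with $N=r_0$, $B=\{z\}$ and $g=-G_{r_0}(\cdot,z)/G(0)$, which is at least $-1/2$ away from $z$. Conclude with (4.1) and (2.5). ∎

**Lemma 4.2.** *Let $H$ be a large integer, let $N>n/2$, and let $\phi\le1/H$ be a weight. Then*
$$\mathbb P\big(\operatorname{Hol}(\phi)>3H^{0.9}\big)\le e^{-H^{2.1}}.$$

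*Proof.* Call a site *deep* if its depth is at least $H^{0.9}$. Let $B$ be a set of $H$ deep sites, and let
$$g=-\lambda\sum_{b\in B}G_{r_0}(\cdot,b),\qquad\lambda=c_0H^{-2/3}.$$
Since $\sum_{b\in B}G(x-b)\le CH^{2/d}$, we have $|g|\le1/2$ for $c_0$ small. By the Cauchy–Schwarz inequality and (2.5),
$$\sum g^2\le C\lambda^2H\sum_{b\in B}t(b)\le\lambda\sum_{b\in B}t(b)^2 .$$
Thus (2.6) and (4.1) give
$$\mathbb P(B\cap A^N=\emptyset)\le\prod_{b\in B}e^{-\lambda t(b)^2}.$$

Let $X$ be the sum of $\phi$ over the deep sites outside $A^N$. If $X\ge2$, then the sum of $\phi(b_1)\cdots\phi(b_H)$ over all ordered $H$-tuples of distinct such sites is at least $\prod_{i<H}(X-i/H)\ge1$. Taking expectations,
$$\mathbb P(X\ge2)\le\Big(\sum_{x\text{ deep}}\phi(x)e^{-\lambda t(x)^2}\Big)^H\le\exp\big(-cH^{2.8-2/3}\big)\le e^{-H^{2.1}}.$$
The remaining sites of $\mathcal R$ contribute at most $2H^{0.9}+2$ to $\operatorname{Hol}(\phi)$. ∎

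**Theorem 4.3 (Global upper bound).** *Let $N=r_0+H$. Then $\omega_N\le e^{-(\kappa_O-o(1))H^2}$. The same bound holds for the probability that a given line meets $A\setminus A^N$, and in particular for the probability that it contains a site of $A$ with $|x_1|\ge N$.*

*Proof.* Let $z=(N-1,0)$, and let $U$ be the box of Proposition 3.2 with $h=H-2$. It is disjoint from $\mathcal R$. Let $\phi$ be the restriction of $P_{N+H}^{(N+H,0)}$ to $D_N\cup\partial D_N$. By (2.3) and (2.4),
$$\phi\le CH^{1-d}\le1/H,\qquad\sum\phi^2\le C/H,\qquad\phi\ge cH^{1-d}\ \text{ on }U.$$
Apply Lemma 2.1 and (2.7) to $g=H^{3/2}\phi$, which is at most $1$. Since $\sum_{\mathcal R}\phi\ge n/2=n\sum_{\mathcal H}\phi$, we get
$$\mathbb E\exp\Big(H^{3/2}\big(cH^{1-d}|A^N\cap U|-\operatorname{Hol}(\phi)\big)\Big)\le e^{CH^2}.$$
By Markov's inequality and Lemma 4.2, we have $|A^N\cap U|\le CH^{d-0.1}$ outside an event of probability at most $2e^{-H^{2.1}}$. Proposition 3.2 with $\beta=0.05$ now gives
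$$\mathbb P(z\in A^N)\le e^{-(\kappa_O-o(1))H^2}.$$
A particle can be frozen at $z+e_1$ only if $z\in A^N$. The bound on $\omega_N$ therefore follows from (2.8), and the other statements from Lemma 2.3. ∎

For fixed $n$ and $\varepsilon>0$, the Borel–Cantelli lemma shows that almost surely all but finitely many sites of $A$ satisfy $|x_1|\le(1+\varepsilon)\sqrt{(d-1)\log\|\bar x\|/\kappa_O}$. This replaces the cone of [7, Theorem 4.1].

## 5. Shape theorem in dimension $d\ge3$

We now show that holes and tentacles appear at the rates found in Section 4, and that they do so almost independently at distant sites.

### 5.1 Proof for the inner error

**Proposition 5.1.** *Let $\varepsilon>0$ and let $h$ be large. Let $z^1,\dots,z^J$ be sites with first coordinate $n/2-h\ge1$, at mutual distance at least $h$. Then*
$$\mathbb P(\exists i:\ z^i\notin A)\ge1-\big(1-e^{-(\kappa_I+\varepsilon)h^2}\big)^J-Je^{-h^{2.01}}.$$

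*Proof.* We work with the process frozen at level $N=r_0+H$, where $H=\lceil h^{1.01}\rceil$. Let $z$ be one of the $z^i$, and let $Q$ be the cube with centre $z$ and radius $\rho=\lceil\sqrt h\rceil$. Let $G_Q$ be its Green function, and set
$$m=\frac1{G_Q(z,z)}=\frac{1+o(1)}{G(0)},\qquad p=q_Q(\cdot,z)=mG_Q(\cdot,z),\qquad\mu=\mathbf 1_{Q^c}\,\Delta p .$$
Thus $\mu(x)$ is the probability that a walk from $x\notin Q$ enters $Q$ at its first step and then visits $z$ before leaving $Q$. The bound on $G$ gives
$$\mu\le C/\rho,\qquad\sum p\le C\rho^2,\qquad\sum_{\mathcal H}p\le C\rho .$$

*Step 1: an upper bound for $\Lambda=\sum u\mu$.* The function $\psi=mG_N(\cdot,z)-p$ satisfies $-\Delta\psi=\mu$ on $D_N$ and $0\le\psi\le G_N(\cdot,z)$. It is harmonic in $Q$, so $\psi\le C/\rho$ everywhere by the maximum principle. By (2.1) and (2.5), its layer sums and $\sum\psi^2$ are at most $CH$. Summing (2.1) over $|j|\le n/2$ gives
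$$n\sum_{\mathcal H}\psi-\sum_{\mathcal R}\psi\le2dm\sum_{j\le n/2}(j-z_1)_++\sum p=(\kappa_I+o(1))h^2 .$$
Apply Lemma 2.1 and (2.7) to $g=h^{1/4}\psi$, which is uniformly $o(1)$. This time we keep the term containing $u$, and obtain
$$\mathbb E\exp\Big(h^{1/4}\big((1-o(1))\Lambda-\operatorname{Hol}(\psi)\big)\Big)\le\exp\big(h^{1/4}(\kappa_I+o(1))h^2\big).$$
Lemma 4.2, applied to $\psi/(CH)$, shows that $\operatorname{Hol}(\psi)\le CH^{1.9}=o(h^2)$ with probability at least $1-e^{-H^{2.1}}$. Hence
$$\mathbb P\big(\Lambda>(\kappa_I+\varepsilon/2)h^2\big)\le2e^{-h^{2.1}}.\tag{5.1}$$

*Step 2: independent clocks.* Fix $M$ and run the particles one at a time. A *trial* for $z$ starts whenever a particle jumps from a site $x\notin Q$ adjacent to $Q$, or is released from a source $x\in Q$. The trial succeeds if the walk of the particle, continued after settling if necessary, visits $z$ before it is next outside $Q$. The site $z$ can be occupied only through a successful trial.

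Given the past, the probability of success is $\mu(x)$ in the first case and $p(x)\le1/2$ in the second. Call *hazard* of the trial minus the logarithm of its failure probability. The total hazard of the trials for $z$ is stochastically bounded by
$$(1+C/\rho)\Lambda+2n\sum_{\mathcal H}p .$$
The last term vanishes unless $Q$ meets $\mathcal H$. In that case $n\le4h$, and the term is $O(h^{3/2})$. By (5.1), the total hazard exceeds $s=(\kappa_I+\varepsilon)h^2$ with probability at most $2e^{-h^{2.1}}$.

The cubes around the $z^i$ are far apart, so their trials do not overlap. Let $E_1,\dots,E_J$ be independent standard exponential variables. We can generate the process by letting the first success for $z^i$ occur at the trial where its cumulative hazard first exceeds $E_i$, and by sampling each trial given its outcome. If all the $z^i$ are occupied, then either $\max_iE_i\le s$ or some total hazard exceeds $s$. Letting $M\to\infty$,
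$$\mathbb P(\forall i:\ z^i\in A^N)\le(1-e^{-s})^J+2Je^{-h^{2.1}}.$$
Finally, $\mathbb P(z^i\in A\setminus A^N)\le e^{-ch^{2.02}}$ by Theorem 4.3. ∎

### 5.2 Proof for the outer error

**Proposition 5.2.** *Let $\varepsilon>0$. There is $K$ such that the following holds for $h$ large. If $z^1,\dots,z^J$ have first coordinate $n/2+h$ and are at mutual distance at least $Kh$, then*
$$\mathbb P(\exists i:\ z^i\in A)\ge(1-o(1))\Big(1-\big(1-e^{-(\kappa_O+\varepsilon)h^2}\big)^{J/2}\Big).$$

*Proof.* Freeze the process at level $N=\max(0,\lfloor n/2-\sqrt h\rfloor)$, and let $y_1=N$. If $N=0$, then $\sigma(y)=n\ge2$. If $N\ge1$, we apply Lemma 2.1 to $g=-P_N^y/2$. Since $\sum_{D_N}P_N^y<N$, it gives
$$\mathbb E\,2^{-\sigma(y)}\le\exp(-n/4+N/2+C).$$
In both cases, $\mathbb P(\sigma(y)\le1)\le Ce^{-\sqrt h/2}$.

Take the sequence $(v_j)$ of Proposition 3.3, with $\varepsilon/2$ in place of $\varepsilon$, for the height $n/2+h-N=h+O(\sqrt h)$. For each $i$, let $T^i$ be a translate of it that contains $z^i$ and whose first site lies on layer $N$. Let $F^i$ be the set of sites of layer $N$ within distance $h^{2/3}$ of that first site. For $K$ large, the sets $T^i\cup F^i$ are disjoint.

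Call $i$ *good* if every site of $F^i$ holds at least two frozen particles. Each index is good with probability $1-o(1)$. By Markov's inequality, at least half of the indices are good with probability $1-o(1)$. This remains true for all sufficiently large finite $M$.

Fix such an $M$, and condition on the frozen stage. The unused stack entries are independent and uniform. Let $i$ be good. The set $F^i$ holds at least $h^{4/3}\ge|T^i|$ spare particles. For each site of $T^i\setminus F^i$ in turn, we ask one of them to follow a fixed path in $F^i$, of length at most $dh^{2/3}$, to the first site of $T^i$. We then ask it to reach the new site through the earlier sites of $T^i$. All these topplings are legal, and they occur with probability at least
$$e^{-O(h^{5/3})}\,e^{-(\kappa_O+\varepsilon/2)(h+O(\sqrt h))^2}\ge e^{-(\kappa_O+\varepsilon)h^2}.$$
This event depends only on the stacks in $T^i\cup F^i$, so these events are conditionally independent for different $i$. By the Abelian property, each of them implies $z^i\in A$. ∎

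### 5.3 Proofs of Theorems 1.2 and 1.3

The upper bounds in Theorem 1.2 are Proposition 4.1 and Theorem 4.3. The lower bounds are Propositions 5.1 and 5.2 with $J=1$.

For Theorem 1.3, let $\bullet\in\{I,O\}$. A union bound over lines gives
$$\mathbb P(\delta_\bullet(n,L)\ge h)\le(2L+1)^{d-1}e^{-(\kappa_\bullet-o(1))h^2}.$$
Together with $\delta_I\le n/2$, this proves the upper bounds in items 1 and 2, and the convergence in item 3.

For the converse, note that a layer of $\mathbb Z_L$ contains at least $(L/Kh)^{d-1}$ sites at mutual distance at least $Kh$. Fix $\eta\in(0,1)$. Let $h$ be $1-\eta$ times the claimed value of $\delta_\bullet$, adjusted by $O(1)$ so that $n/2\pm h$ is an integer. For $\varepsilon$ small, there is room for $J=\lceil e^{(\kappa_\bullet+2\varepsilon)h^2}\rceil$ such sites. Propositions 5.1 and 5.2 then give $\mathbb P(\delta_\bullet\ge h)\to1$.

Finally, take $L=n^\alpha$ and $h=b\sqrt{\log n}+O(1)$. Let $J$ be the integer part of the smaller of $(L/Kh)^{d-1}$ and $e^{(\kappa_\bullet+\varepsilon)h^2}$. Since $\varepsilon$ is arbitrary, the same propositions give
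$$\mathbb P\big(\delta_\bullet(n,n^\alpha)>b\sqrt{\log n}\big)\ge n^{\min(0,\ \alpha(d-1)-\kappa_\bullet b^2)-o(1)}.$$
This proves the divergence in item 3. Theorem 1.1 for $d\ge3$ is a special case of items 1 and 2. ∎

## 6. Shape theorem in dimension $2$

Let $d=2$, $\ell=\log n$ and $L=n^\alpha$. Limits now refer to $n\to\infty$. An event is *negligible* if its probability is $O(n^{-a})$ for every $a$. All such bounds below are uniform in the sites involved, so they survive polynomial unions.

For $0\le z_1<r\le n$ and $k=r-z_1$, put $\Gamma_{r,z}=G_r(\cdot,z)/4k$. By (2.1) and (2.2), this is a weight with
$$\sum_{\mathcal H}\Gamma_{r,z}=\frac12,\qquad\sum\Gamma_{r,z}=z_1+\frac k2 .$$
Note that $P_r^y=\Gamma_{r,y-e_1}$ on $D_r$. We also set
$$V(g,g')=\sum_{\mathcal R}gg'-n\sum_{\mathcal H}gg'.$$
The following estimates are proved in Section 6.3.

**Lemma 6.1.**

1. *We have $\Gamma_{r,z}\le C\log(2k)/k$. The sum of $\Gamma_{r,z}^2$ over layer $j$ is at most $C/(1+|j-z_1|)$, and $\sum\Gamma_{r,z}^2\le\frac\ell{2\pi}+C\log(2k)$.*
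2. *If $R$ is an integer with $n/4\le R<\min(z_1,z_1')$, then*
$$\sum_{|x_1|\le R}\Gamma_{r,z}\Gamma_{r',z'}=\frac1{2\pi}\log_+\frac n{(r-R)+(r'-R)+|z_2-z_2'|}+O(1).$$
3. *If $n/2<r<r'\le n/2+b\le n$ and $\psi^y=P_r^{(r,y)}-P_{r'}^{(r',y)}$, then $\sum_{y\in\mathbb Z}V(\psi^0,\psi^y)^2\le Cb$.*

### 6.1 Proof for the upper bounds

Let $k=\lceil\ell^{0.6}\rceil$ and fix $\lambda>0$. For $z_1\ge0$ and $t(z)\ge k$, apply Lemma 2.1 with $N=r_0$, $B=\{z\}$ and $g=-\lambda\Gamma_{z_1+k,z}$. Since $g=o(1)$ uniformly, we have $\log(1+g)\ge g-(\frac12+o(1))g^2$. Therefore
$$\mathbb P(z\notin A)\le\exp\Big(-\lambda\big(t(z)-k/2\big)+(1+o(1))\frac{\lambda^2\ell}{4\pi}\Big).$$
Take $\lambda=2\sqrt{\pi\alpha}$, and sum over the sites of $\mathbb Z_L$ with depth at least $(\sqrt{\alpha/\pi}+\varepsilon)\ell$. The sum is at most $n^{-\lambda\varepsilon+o(1)}$. This proves the upper bound on $\delta_I$.

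The upper bound on $\delta_O$ follows from Lemma 2.3, a union bound over lines, and the next proposition.

**Proposition 6.2.** *For fixed $a>0$ and $N=r_0+\lceil a\ell\rceil$, we have $\omega_N\le n^{-\pi a^2+o(1)}$.*

*Proof.* Fix $\varepsilon\in(0,a/2)$. Let $m=\lceil\varepsilon\ell\rceil$, $\phi=P_{N+m}^{(N+m,0)}$ and $X=\sum_{A^N}\phi$. We think of $X$ as the smoothed height of the boundary above the origin.

*Step 1: $X$ is rarely large.* Lemma 2.1 with $g=\lambda\phi$, and the inequality $\log(1+g)\ge g-g^2/2$ for $g\geq0$, give
$$\mathbb E\,e^{\lambda(X-n/2)}\le\exp\Big(\frac{\lambda^2}2\Big(\frac\ell{2\pi}+C\Big)\Big)\qquad(\lambda\ge0).$$
Hence
$$\mathbb P(X>N-2m)\le n^{-\pi(a-2\varepsilon)^2+o(1)}.\tag{6.1}$$

*Step 2: there are no nearby holes below $X-k$.* Let $z$ satisfy
$$n/2-\ell^2\le z_1\le N-k,\qquad|z_2|\le\ell^4,\tag{6.2}$$
and let $\Gamma=\Gamma_{z_1+k,z}$. Then $\sum_{D_N}(\phi-\Gamma)^2\le C\log\ell$. Indeed, on the layers $|j|\le\lfloor n/2-2\ell^2\rfloor$, each of the three scalar products equals $\frac\ell{2\pi}+O(\log\ell)$ by Lemma 6.1(2). The other $O(\ell^2)$ layers contribute $O(\log\ell)$ by Lemma 6.1(1).

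The function $g=\ell^{1/2}(\phi-\Gamma)$ is uniformly $o(1)$ on $D_N\cup\partial D_N$. It is nonnegative on $\partial D_N$, superharmonic on $D_N\setminus\{z\}$, and has sum zero on $\mathcal H$. Since $\sum_{A^N}\Gamma\le z_1+k/2$, Lemma 2.1 gives
$$\mathbb E\big[\mathbf 1_{z\notin A^N}\exp\big(\ell^{1/2}(X-z_1-k/2)\big)\big]\le e^{C\ell\log\ell}.$$
As $\ell^{1/2}k\ge\ell^{1.1}$, the event $\{z\notin A^N,\ X\ge z_1+k\}$ is negligible.

*Step 3: there is little mass above $X-k$.* Suppose that $X\le N-2m$, and let $J=\lfloor X-k\rfloor$. With $r=N+m$, the sum of $\phi$ over all layers $j\le J$ is at least $(r+J)^2/4r\ge J$. Outside a negligible event, the sites of these layers that are not in $A^N$ carry a total weight $O(1)$:

- The layers below $-n/2+\ell^2$ have total weight $O(\ell^4/n)$.
- The vacant sites of depth at least $\ell^2$ have total weight at most $1$, by Lemma 2.2 and Markov's inequality.
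- The sites with $x_1\ge n/2-\ell^2$ and $|x_2|>\ell^4$ have total weight $O(1)$, by (2.3).
- The remaining sites satisfy (6.2), and are occupied by Step 2.

Thus the sum of $\phi$ over $A^N\cap\{x_1>J\}$ is at most $X-J+C\le2k$.

Let $U$ be the box of Proposition 3.2 with centre $z^*=(N-1,0)$ and $h=m$. It lies in $\{x_1>J\}$, and $\phi\ge c/m$ on $U$ by (2.4). So $|A^N\cap U|\le Cmk$. Since $m^2/k$ is of order $\ell^{1.4}$, Proposition 3.2(2) shows that $\{z^*\in A^N,\ X\le N-2m\}$ is negligible.

With (6.1), this gives $\mathbb P(z^*\in A^N)\le n^{-\pi(a-2\varepsilon)^2+o(1)}$. We conclude with (2.8), as in Theorem 4.3, and let $\varepsilon\to0$. ∎

### 6.2 Proof for the lower bounds

Fix $a$ with $\pi a^2>\alpha$, and freeze the process at $N=r_0+\lceil a\ell\rceil$. By Proposition 6.2 and Lemma 2.3, with probability $1-o(1)$ we have $A=A^N$ on $\mathbb Z_L$. In that case $\sigma=\mathbf 1_A$ on $\mathbb Z_L$.

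Fix an integer $s\ge3$ and put $b_i=\lceil n^{i/s}\rceil$. For $1\le i\le s-1$ and $|y|\le L/2$, let $\phi_i^y$ be the restriction of $P_{r_0+b_i}^{(r_0+b_i,y)}$ to $D_N\cup\partial D_N$. By (2.3), these weights are at most $Cn^{-1/s}$ everywhere, and at most $C/n$ on $\mathcal H$. Define
$$X(g)=\sum\sigma g-n\sum_{\mathcal H}g,\qquad\Xi(\phi)=\sum|\sigma-\mathbf 1_{\mathcal R}|\,\phi .$$
For any weight $\phi$, we have $\Xi(\phi)\le\operatorname{Hol}(\phi)+C\ell+\sum_{\partial D_N}\sigma\phi$. Lemma 2.2 and Jensen's inequality therefore give
$$\mathbb E\,e^{c\,\Xi(\phi)}\le n^C.\tag{6.3}$$
In particular, the event $\mathcal G=\{\Xi(\phi_i^y)\le\ell^2\text{ for all }i,y\}$ has a negligible complement.

**Lemma 6.3.** *Uniformly over the linear combinations $g$ of the $\phi_i^y$ whose coefficients have a bounded sum of absolute values,*
$$\mathbb E\big[\mathbf 1_{\mathcal G}\,e^{X(g)}\big]=\exp\big(\tfrac12V(g,g)+o(1)\big).$$

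*Proof.* Let $\Pi_g=\prod(1+g)^\sigma/\prod_{\mathcal H}(1+g)^n$. The equality case of Lemma 2.1 gives $\mathbb E\Pi_g=1$. We have $|g|\le C\bar\phi$ for some convex combination $\bar\phi$ of the $\phi_i^y$. Moreover $\sum_{\mathcal R}g^2=O(\ell)$ and $n\sum_{\mathcal H}g^2=O(1)$. Expanding the logarithms gives
$$\log\Pi_g=X(g)-\tfrac12V(g,g)+O\big(n^{-1/s}(\ell+\Xi(\bar\phi))\big).$$
On $\mathcal G$ the error is $o(1)$, so it remains to show that $\mathbb E[\mathbf 1_{\mathcal G^c}\Pi_g]=o(1)$.

The same expansion for $4g$ gives $\Pi_g^2\le n^C\,\Pi_{4g}^{1/2}\exp(Cn^{-1/s}\Xi(\bar\phi))$. By the Cauchy–Schwarz inequality and (6.3), $\mathbb E\Pi_g^2\le n^C$. The claim follows because $\mathcal G^c$ is negligible. ∎

By Lemma 6.1(2),
$$V(\phi_i^y,\phi_j^{y'})=\frac1{2\pi}\log_+\frac n{\max(b_i,b_j,|y-y'|)}+O(1).\tag{6.4}$$
For $1\le i\le s-2$, let $\psi_i^y=\phi_i^y-\phi_{i+1}^y$. Put $\psi^y=\sum_i\psi_i^y=\phi_1^y-\phi_{s-1}^y$ and $v=\ell/(2\pi s)$. Then (6.4) gives
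$$V(\psi_i^y,\psi_i^y)=v+O(1),\qquad V(\psi_i^y,\psi_j^{y'})=O(1)\ \text{ if }i\ne j\text{ or }|y-y'|\ge b_{j+1}.\tag{6.5}$$

*Step 1: first moment.* Fix a real $\lambda$ with $|\lambda|<2\sqrt{\pi\alpha}$. Take $\varepsilon>0$ so small that $\beta=(\lambda^2/2+|\lambda|\varepsilon)/2\pi<\alpha$. Define
$$Z(y)=\mathbf 1_{\mathcal G}\exp\Big(\lambda X(\psi^y)-\frac{\lambda^2}2V(\psi^y,\psi^y)\Big)\prod_{i=1}^{s-2}\mathbf 1\big\{|X(\psi_i^y)-\lambda v|\le\varepsilon v\big\}.$$
Without the last product, this variable has mean $1+o(1)$ by Lemma 6.3. The indicator that a given constraint fails is at most the sum of the two variables $\exp\big(\pm\varepsilon(X(\psi_i^y)-\lambda v)-\varepsilon^2v\big)$. By Lemma 6.3 and (6.5), the corresponding loss in the mean is at most $Ce^{-\varepsilon^2v/2}$. Hence $\mathbb EZ(y)=1+o(1)$.

*Step 2: second moment.* If $|y-y'|>b_{s-1}$, we drop the constraints and get
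$$\mathbb E\,Z(y)Z(y')\le\exp\big(\lambda^2V(\psi^y,\psi^{y'})+o(1)\big).$$
Here $V(\psi^y,\psi^{y'})$ is bounded, by (6.5). By Lemma 6.1(3), the average of its absolute value over all pairs is at most $C\sqrt{b_{s-1}/L}=o(1)$. These pairs therefore contribute at most $1+o(1)$ to the average of $\mathbb E\,Z(y)Z(y')$.

Otherwise, let $i\in\{0,\dots,s-2\}$ be the smallest index such that $|y-y'|\le b_{i+1}$, and put $\theta=(i+1)/s<1$. In $Z(y')$, we use the constraints to bound $\lambda X(\psi_j^{y'})$ by $(\lambda^2+|\lambda|\varepsilon)v$ for each $j\ge i$. There are at most $s-1-i$ such indices. We then drop all constraints, and apply Lemma 6.3 and (6.5) to obtain
$$\mathbb E\,Z(y)Z(y')\le C\exp\big((s-1-i)(\lambda^2/2+|\lambda|\varepsilon)v\big)=Cn^{\beta(1-\theta)}.$$
The proportion of such pairs is at most $Cn^{\theta-\alpha}$. Their contribution tends to zero, because
$$\beta(1-\theta)+\theta-\alpha=(\beta-\alpha)(1-\theta)+\theta(1-\alpha)<0 .$$

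It follows that the average of $Z(y)$ over $|y|\le L/2$ tends to $1$ in $L^2$. With probability $1-o(1)$, some $Z(y)$ is thus positive, and then $|X(\psi^y)-(s-2)\lambda v|\le s\varepsilon v$.

Next, apply Lemma 6.3 to $g=\pm\sqrt s\,\phi_{s-1}^y$. By (6.4) and a union bound, $\max_y|X(\phi_{s-1}^y)|\le(\alpha+1)\ell/\sqrt s$ with probability $1-o(1)$. Hence, with probability $1-o(1)$, there is $y$ such that
$$\Big|X(\phi_1^y)-\frac{\lambda\ell}{2\pi}\Big|\le\Big(\frac\varepsilon{2\pi}+\frac{|\lambda|}{\pi s}+\frac{\alpha+1}{\sqrt s}\Big)\ell .\tag{6.6}$$

*Step 3: back to the aggregate.* We have $X(\phi_1^y)=\sum(\sigma-\mathbf 1_{\mathcal R})\phi_1^y+O(1)$. Consider the part of this sum coming from $\{x_1<0\}\cup\mathbb Z_L^c$. On the layers with $|t(x)|\le\ell^2$, the restriction of $\phi_1^y$ to this set has layer sums at most $Cb_1/n$. This follows from (2.3) and $L\ge n$ for the upper layers, and from the value $(r+j)/2r$ of the layer sums for the lower ones. Outside a negligible event, these layers therefore contribute at most $C\ell^2b_1/n$ in absolute value, by (6.3). The deeper layers contribute at most $1$, by Lemma 2.2.

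The rest of the sum comes from $\mathbb Z_L\cap\{x_1\ge0\}$, where $\sigma=\mathbf 1_A$ with probability $1-o(1)$. Since $\phi_1^y$ is a weight, we conclude that with probability $1-o(1)$, for all $|y|\le L/2$,
$$-\delta_I(n,L)-C\le X(\phi_1^y)\le\delta_O(n,L)+C .$$
Now use (6.6), with $\lambda$ close to $\pm2\sqrt{\pi\alpha}$, $\varepsilon$ small and $s$ large. Both errors are at least $(\sqrt{\alpha/\pi}-o(1))\ell$ in probability. This completes the proof of Theorem 1.1. ∎

### 6.3 Auxiliary proofs

*Proof of Lemma 6.1.* For $|\xi|\le\pi$, define $\gamma\ge0$ by $\cosh\gamma=2-\cos\xi$. Then $\gamma=|\xi|+O(|\xi|^3)$ and $\gamma\ge c|\xi|$. Let $\hat\Gamma(j,\xi)$ be the Fourier transform of $\Gamma_{r,z}(j,z_2+\cdot)$. It vanishes at $j=\pm r$ and solves
$$\hat\Gamma(j+1)+\hat\Gamma(j-1)-2\cosh\gamma\;\hat\Gamma(j)=-\mathbf 1_{j=z_1}/k .$$
Hence
$$\hat\Gamma(j,\xi)=e^{-\gamma|j-z_1|}\cdot\frac{1-e^{-2\gamma(r-j\vee z_1)}}{2k\sinh\gamma}\cdot\frac{1-e^{-2\gamma(r+j\wedge z_1)}}{1-e^{-4\gamma r}}.\tag{6.7}$$

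(1) In (6.7), the second factor is at most $\min(1,1/(2k\gamma))$ and the third is at most $1$. Fourier inversion gives the pointwise bound. By Parseval's identity, the sum of $\Gamma_{r,z}^2$ over a layer at distance $i\ge1$ from $z$ is at most
$$\frac1{2\pi}\int_{-\pi}^\pi e^{-2\gamma i}\,d\xi=\frac1{2\pi i}+O(i^{-2}).$$
For $i=0$ it is at most $1$. There are at most $2n$ layers below $z$ and $k$ layers above it, which gives the last bound.

(2) Write $k'=r'-z_1'$. The frequencies $|\xi|\le1/n$ contribute $O(1)$, since $\hat\Gamma\le1$. For $|\xi|\ge1/n$ and $|j|\le R$, replacing the third factor of (6.7) by $1$ changes $\hat\Gamma$ by $O(e^{-c|\xi|n})$. The second factor equals $\frac\gamma{\sinh\gamma}\int_0^1e^{-2\gamma k\tau}d\tau$. Summing a geometric series in $j$, we get
$$\sum_{|j|\le R}\hat\Gamma\hat\Gamma'=\int_0^1\!\!\int_0^1\frac{e^{-|\xi|b(\tau,\tau')}}{2|\xi|}\,d\tau\,d\tau'+O\big(1+ne^{-c|\xi|n}\big),$$
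where $b(\tau,\tau')=z_1+z_1'-2R+2k\tau+2k'\tau'$. The error term has integral $O(1)$ in $\xi$. For $b\ge1$ and $w\ge0$,
$$\int_{1/n}^\pi e^{-b\xi}\cos(w\xi)\,\frac{d\xi}\xi=\log_+\frac n{b+w}+O(1).$$
Finally, $b(\tau,\tau')$ lies between $\min(\tau,\tau')$ and $2$ times $(r-R)+(r'-R)$. Parseval's identity, with $w=|z_2-z_2'|$, gives the claim.

(3) The transform of $P_r^{(r,0)}$ on layer $j$ is $\sinh(\gamma(r+j))/\sinh(2\gamma r)\le e^{-\gamma(r-j)}$. Its derivative in $r$ is at most $C\tilde\gamma\,e^{-\gamma(r-j)}$ in absolute value, where $\tilde\gamma=\gamma+1/n$. Hence, for $|j|\le n/2$,
$$|\hat\psi^0(j,\xi)|\le C\min(1,b\tilde\gamma)\,e^{-\gamma(n/2-j)}.$$
The numbers $V(\psi^0,\psi^y)$ are the Fourier coefficients of
$$F(\xi)=\sum_{|j|\le n/2}\hat\psi^0(j,\xi)^2-n\,\hat\psi^0(0,\xi)^2 .$$
We have $|F|\le C\min(1,b\tilde\gamma)^2/\tilde\gamma\le C\min(b,1/|\xi|)$. Thus $\int F^2\le Cb$, and Parseval's identity concludes the proof. ∎
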